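\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Special Points on Curves of Given Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a non-special curve of degree $d$ and genus $g$ in a Shimura variety, defined over a number field $k$, has $O\big((d+g)^{1+\eps}[k:\Q]^\eps\big)$ special points. The bound is unconditional, it does not involve the height of the curve, and the exponent $1$ is best possible.
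\end{abstract}

\maketitle

\section{Introduction}

\noindent
Let $S=\Gamma\backslash\cD$ be a connected Shimura variety. Here $\cD$ is the Hermitian symmetric domain of an adjoint group $G$ over $\Q$ with Lie algebra $\fg$, and $\Gamma$ is a congruence subgroup of $G(\Q)^+$. The variety $S$ has a canonical model over a number field $k_0$. Sending $\tau\in\cD$ to the step $F^1_\tau\fg_\C$ of its Hodge filtration gives the Borel embedding
\[
\cD\subset\PP(V_\C),\qquad V=\textstyle\bigwedge^{\dim S}\fg .
\]
We fix a basis of a $\Gamma$-stable lattice in $\fg$, and write $S(\kappa,H)$ for the image in $S$ of the set of algebraic points of $\cD$ of degree at most $\kappa$ and absolute multiplicative height at most $H$. We also fix a projective embedding of the Baily--Borel compactification of $S$. For an irreducible closed algebraic curve $Z\subset S$ of geometric genus $g(Z)$ we put
\[
\chi(Z)=\deg Z+g(Z).
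\]

A weakly special curve, that is, a totally geodesic one, has either no special points or infinitely many, and in the second case it is called special. Any other curve has finitely many special points, by the Andr\'e--Oort conjecture \cite{pst}. We ask how large this finite number can be. The arguments in the literature measure $Z$ by its degree, and a bound in terms of the degree alone must be at least quadratic, already in the plane $Y(1)^2$. On the other hand, plane curves of degree $d$ and genus $g$ depend on only $3d+g-1$ parameters. This suggests that the true bound is linear in $\chi(Z)$. We prove it up to an $\eps$ in the exponent.

\begin{thm}
\label{mainthm}
Fix $S$, an integer $\kappa\ge1$ and $\eps>0$. There is a constant $c$ such that every irreducible curve $Z\subset S$ that is not weakly special has the following properties.
\begin{enumerate}
\item For all $H\ge1$, the set $Z\cap S(\kappa,H)$ has at most $c\,\chi(Z)^{1+\eps}H^\eps$ elements.
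\item If $Z$ is defined over a finite extension $k$ of $k_0$, then the number of special points on $Z$ is at most
\[
c\,\chi(Z)^{1+\eps}\,[k:k_0]^\eps .
\]
\end{enumerate}
\end{thm}

\noindent
The second statement follows from the first by the strategy of Pila and Zannier \cite{pz}. For the first, we cover $Z$ by small hyperbolic discs. In each disc the points to be counted lie on an auxiliary hypersurface, as in Bombieri and Pila \cite{bp}. The difficulty is that a single disc may hold very many of them. We show in Section~\ref{proof} that a proportional amount of a certain gradient flow then crosses the disc, and that on average a flow line crosses few such discs.

In Section~\ref{apps} we give examples, compare the theorem with earlier work, and deduce the following bound, in which no degree appears.

\begin{cor}
\label{maincor}
Let $B$ be a smooth geometrically connected curve of genus $g$ with $s$ punctures over a number field $k$, and let $A\to B$ be a principally polarized abelian scheme of relative dimension $n$. The number of isomorphism classes of polarized complex fibers with complex multiplication is either infinite or at most
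\[
c(n,\eps)\,(g+s+1)^{1+\eps}\,[k:\Q]^\eps .
\]
\end{cor}

\section{Periods, Osculating Spaces, and Gradient Lines}
\label{prelim}

\noindent
From now on $\chi=\chi(Z)$. The letter $C$ stands for a positive constant that may change from one occurrence to the next. Such constants, and implied ones, depend only on $S$, $\kappa$, $\eps$ and an integer $T\ge1$, which Lemma~\ref{siegel} will fix in terms of these.

We may suppose that $\Gamma$ is neat. Indeed, $S$ is the quotient of a Shimura variety $S'$ of neat level by a finite group. The set $S(\kappa,H)$ is the image of $S'(\kappa,H)$, and the preimage of $Z$ consists of $O(1)$ curves $Z'$ of degree $O(\chi)$. An element of the group that acts nontrivially on the smooth complete model of $Z'$ has $O(\chi)$ fixed points there, by B\'ezout's theorem. So $\chi(Z')\ll\chi$ by the Hurwitz formula.

Let $d$ be the invariant distance on $\cD$. By the Schwarz lemma, holomorphic maps from the hyperbolic disc $\DD$ to $\cD$ are $C$-Lipschitz. Fix $o\in\cD$ and put $\delta(\tau)=1+d(o,\tau)$. Our basis defines Hermitian norms on $\fg_\C$ and on the spaces constructed from it, and the Cartan decomposition gives
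\begin{equation}
\label{cartan}
\log\|\alpha^{\pm1}\|\ll\delta(\alpha o)\ll1+\log\|\alpha\|
\qquad(\alpha\in G(\R)^+).
\end{equation}

Let $\overline S$ be a smooth projective toroidal compactification whose boundary has simple normal crossings \cite{amrt}. The monodromy around each boundary divisor is unipotent and nontrivial. Let $y\ge2$ be minus the logarithm of the norm of a section defining the boundary; we view $y$ also as a function on $\cD$. The real oriented blow-up $\widehat S$ of $\overline S$ along the boundary is a compact manifold with corners whose interior is $S$. We fix a Riemannian metric on it and write $\hat\ell$ for the length of paths in this metric.

Put $W=\mathrm{Sym}^TV$, and let $E$ be the canonical extension to $\overline S$ of the associated flat bundle \cite{deligne}. We realize $E$ as a subbundle of $L^{\oplus N}$ for a line bundle $L$, and give it the metric induced by a metric on $L$.

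\begin{lem}
\label{growth}
Let $\tau,\tau'\in\cD$ and $H\ge2$.
\begin{enumerate}
\item If $\tau$ has degree at most $\kappa$ and height at most $H$, then $\delta(\tau)\ll\log H$. If moreover $\tau'\in\Gamma\tau$, then $\tau'$ has height at most $H^Ce^{C\delta(\tau')}$.
\item We have $d(\tau,\gamma\tau)\ge e^{-C\delta(\tau)}$ for $1\ne\gamma\in\Gamma$, and $\log y(\tau)\ll\delta(\tau)$.
\item The norm that the metric of $E$ defines on $W_\C$ at $\tau$ agrees with the fixed norm up to a factor $e^{C\delta(\tau)}$.
\item If a path $\beta$ in $S$ lifts to a path from $\tau$ to $\tau'$, then
\[
d(\tau,\tau')\ll\hat\ell(\beta)+\log y(\tau)+\log y(\tau').
\]
\end{enumerate}
\end{lem}

\begin{proof}
The geodesic symmetry at $\tau$ acts as $-1$ on $F^1_\tau\oplus\overline{F^1_\tau}$ and as $1$ on its orthogonal complement for the Killing form. In the situation of (1), its matrix entries therefore have bounded degree and height at most $H^C$. It moves $o$ by $2d(o,\tau)$, so \eqref{cartan} gives $\delta(\tau)\ll\log H$. If $\tau'=\gamma\tau$, then $\delta(\gamma o)\le\delta(\tau)+\delta(\tau')$, and \eqref{cartan} bounds the integer matrix $\gamma$. This proves (1).

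Write $\tau=\alpha o$ and suppose that $\eta=d(\tau,\gamma\tau)$ is small. Then $\alpha^{-1}\gamma\alpha$ is within $O(\eta)$ of the compact stabilizer of $o$. By Kronecker's theorem the eigenvalues of $\gamma$ are roots of unity, so $\gamma$ is unipotent, as $\Gamma$ is neat. Hence $\|\alpha^{-1}\gamma\alpha-1\|\ll\eta^{1/C}$. Since $\gamma-1$ is a nonzero integer matrix, we get the first half of (2). If $y(\tau)$ is large, some loop around a boundary divisor through the image of $\tau$ has invariant length $O(1/y(\tau))$, by the Schwarz lemma on a punctured disc. The second half follows.

Choose a compact subset of the universal cover of $\widehat S$ that maps onto $\widehat S$, and let $\mathcal F$ be its intersection with $\cD$. The Schwarz lemma on punctured polydiscs gives $\delta\ll\log y$ on $\mathcal F$. In local coordinates $q_i$ at the boundary, a frame of $E$ differs from a flat frame by $\exp(\sum N_i\log q_i)$ with commuting nilpotent $N_i$. So on $\mathcal F$ the norms in (3) agree up to a factor $y^C$. A general $\tau$ is $\gamma\tau_0$ with $\tau_0\in\mathcal F$, and $\delta(\gamma o)\ll\delta(\tau)$ by (2). This gives (3). In (4) we may take $\tau\in\mathcal F$. Then $\tau'\in\gamma\mathcal F$ with $\gamma$ of word length $O(1+\hat\ell(\beta))$, because $\widehat S$ is compact, and the estimate follows.
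\end{proof}

\noindent
Let $X$ be the smooth complete model of $Z$. A fixed rational function on $S$ that is regular at the generic point of $Z$ has degree $O(\chi)$ on $X$. If $f$ and $x$ have degree $O(\chi)$ and $x$ is not constant, then $df/dx$ also has degree $O(\chi)$, because $X$ has genus at most $\chi$.

The lines $\tau^T\subset W_\C$ form the last step of the Hodge filtration, so they define an algebraic line subbundle of $E|_S$ \cite{schmid}. Cover $S$, once and for all, by finitely many affine open sets on which $L$ is trivial and this subbundle has a generator $v$. Take one that meets $Z$, and an affine coordinate $x$ that is not constant on $Z$. With $\nabla_x$ the covariant derivative along $d/dx$, we put $\be_0=1$ and
\[
\be_j=v\wedge\nabla_xv\wedge\dots\wedge\nabla_x^{j-1}v\in\textstyle\bigwedge^j\C(X)^N .
\]
The entries of these vectors have degree $O(\chi)$. Let $n\le\dim W$ be maximal with $\be_n\ne0$. Using Euclidean norms, we define
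\begin{equation}
\label{udef}
\theta_j=\frac{\|\be_{j-1}\|\,\|\be_{j+1}\|}{\|\be_j\|^2}\,|dx|,
\qquad u_m=\log\frac{\theta_1}{\theta_m}\qquad(1\le j,m<n).
\end{equation}
A \emph{model} for $u_m$ is a function $w=a_1^2a_{m-1}a_{m+1}/(a_2a_m^2)$, where $a_j$ is a nonzero entry of $\be_j$ for each $j$. There are $O(1)$ models, each of degree $O(\chi)$.

Deleting $O(\chi)$ points from $X$, we obtain a hyperbolic surface $U$ that maps to our affine open set and on which
\begin{itemize}
\item $dx$ and the nonzero entries of the $\be_j$ have no zeros or poles;
\item no nonconstant quotient of two entries takes the value $1$;
\item $dw$ has no zeros if $w$ is a nonconstant model.
\end{itemize}
Unless we say otherwise, lengths, gradients and areas on $U$ refer to the metric coming from $|dz|/(1-|z|^2)$ on $\DD$. The area of $U$ is $O(\chi)$.

A \emph{chart} is a universal covering $\varpi:\DD\to U$ together with a lift $\phi:\DD\to\cD$ of the resulting map to $S$. By Harish-Chandra's realization of $\cD$ as a bounded domain, the closure of $\cD$ misses a hyperplane of $\PP(V_\C)$. Normalizing by an equation of this hyperplane, we represent $\phi$ by a holomorphic map $\Phi:\DD\to V_\C$ with $1\ll\|\Phi\|\ll1$. Put $F=\Phi^T$, $e_0=1$ and
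\[
e_j=F\wedge F'\wedge\dots\wedge F^{(j-1)},\qquad
\vartheta_j=\frac{\|e_{j-1}\|\,\|e_{j+1}\|}{\|e_j\|^2}.
\]
In the flat frame, $v$ is a nowhere vanishing multiple of $F$. So $F(\DD)$ spans a space of dimension $n$, and for $j\le n$ the vector $e_j(z)$ is nonzero and defines the osculating $j$-plane $\Pi_j(z)\subset W_\C$.

We write $\dist$ for the Fubini--Study distance between the Pl\"ucker points of two subspaces of equal dimension. It bounds the distance from a unit vector in one of them to the other. By Pl\"ucker's formula, $\vartheta_j$ is the speed of $\Pi_j$ for this distance. The same speed, computed with the metric of $E$, is $\theta_j/|dz|$. Lemma~\ref{growth}(3) and the Schwarz lemma thus give
\begin{equation}
\label{speed}
\vartheta_j\,|dz|=e^{O(\delta(\phi(z)))}\,\theta_j,
\qquad \vartheta_1\ll(1-|z|^2)^{-1}.
\end{equation}

\begin{lem}
\label{schottky}
In any chart, $\log(\theta_j/|dz|)$ differs from a harmonic function by $O(1)$ on $|z|\le\frac34$. For each $m$ there is a model $w$ such that $u_m+\log|w|$ and its gradient are $O(1)$ on $|z|\le\frac34$.
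\end{lem}

\begin{proof}
Let $a_j$ be an entry of $\be_j$ of largest modulus at $0$. The entries of $\be_j/a_j$ have modulus at most $1$ at $0$, and the nonconstant ones omit $0$, $1$ and $\infty$. By Schottky's theorem they are bounded on $|z|\le\frac78$. Hence $\log\|\be_j\|-\log|a_j|$ and its gradient are bounded on $|z|\le\frac34$.
\end{proof}

\noindent
A \emph{gradient arc} of $u=u_m$ is a rectifiable arc in $X$, with interior in $U$, whose tangent has the direction of $\nabla u$ almost everywhere.

\begin{lem}
\label{flow}
There is a measure $\nu$ of total mass $O(\chi)$ on the gradient arcs of $u$ such that
\begin{equation}
\label{superpose}
\int\mathrm{length}(\beta\cap R)\,d\nu(\beta)=\int_R|\nabla u|\,dA
\end{equation}
for every Borel set $R\subset U$, and such that $\int\hat\ell(\beta)\,d\nu(\beta)\ll\chi^2$.
\end{lem}

\begin{proof}
We use a theorem of Smirnov \cite{smirnov}, in the form \cite[Thm.~5.1]{ps}. Let $\mathcal T$ be a $1$-current such that $\mathcal T$ and $\partial\mathcal T$ have finite mass $\mathbf M$. Suppose that no nonzero cycle $\mathcal T'$ satisfies $\mathbf M(\mathcal T)=\mathbf M(\mathcal T')+\mathbf M(\mathcal T-\mathcal T')$. Then $\mathcal T=\int[\beta]\,d\nu(\beta)$ for a measure $\nu$ on arcs, where $\nu$ has mass $\frac12\mathbf M(\partial\mathcal T)$ and the integral of the lengths of the arcs equals $\mathbf M(\mathcal T)$.

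We apply this to $\mathcal T(\omega)=\int\omega(\nabla u)\,dA$, which does not depend on the conformal metric, measuring masses with a smooth conformal metric on $X$. The Laplacian of $\log\|\be_j\|$ has total variation $O(\chi)$, so $\mathbf M(\partial\mathcal T)\ll\chi$. A cycle $\mathcal T'$ as above is given by a field $\psi\nabla u$ with $0\le\psi\le1$, and testing it on the differentials of the truncations of $u$ shows that it is zero.

The equality of masses forces almost every arc to follow $\nabla u$. Hence
\begin{equation}
\label{finsler}
\int\Big(\int_\beta\rho\Big)d\nu(\beta)=\int\rho(\nabla u)\,dA
\end{equation}
for every Borel function $\rho\ge0$ on the tangent bundle that is homogeneous of degree one. As $u$ increases along the arcs, a point where $u=\pm\infty$ can only be an endpoint. At every other point of $X$ the function $u$ is smooth, and \eqref{finsler} applied to small discs shows that the arcs through that point have measure zero. So almost all arcs are gradient arcs, and \eqref{superpose} is a case of \eqref{finsler}.

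For the last estimate, cover $\overline S$ by finitely many polydiscs $|q_i|\le1$ whose coordinates are rational functions, the boundary being a union of coordinate hyperplanes. On each of them the metric of $\widehat S$ is $O(\sum_b|d\arg b|)$, where $b$ runs over the functions $q_i-3$ and $q_i-3\sqrt{-1}$ and the coordinates that define the boundary. Moreover, $\log\|\be_j\|$ is, up to an additive constant, the average of $\log|a|$ over the linear combinations $a$ of the entries of $\be_j$ with coefficient vector on the unit sphere. By \eqref{finsler} it now suffices to prove that
\[
\int|d\arg b\,(\nabla\log|a|)|\,dA=\int_X|d\arg a\wedge d\arg b|\le2\pi^2\deg a\,\deg b
\]
for nonconstant $a,b\in\C(X)$. This is the amoeba estimate of Passare and Rullg\aa rd \cite{pr}. If we prescribe $\arg a$ and $\arg b$ modulo $\pi$, the nondegenerate solutions are isolated intersection points of the curves
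\[
a(z)=\zeta\,\overline{a(z')},\qquad b(z)=\zeta'\,\overline{b(z')}
\]
on the product of $X$ with its complex conjugate. These curves move in base point free linear systems and have intersection number $2\deg a\deg b$. The area formula gives the inequality.
\end{proof}

\section{Proof of the Main Theorem}
\label{proof}

\noindent
For part (1) of Theorem~\ref{mainthm}, we may assume that $\eps<1$, that $H\ge\chi$, and that $H$ exceeds any given constant. The symbol $o(1)$ refers to $H\to\infty$, uniformly in $Z$. With $r=H^{-\eps}$, we will prove
\begin{equation}
\label{goal}
\#\big(Z\cap S(\kappa,H)\big)\ll\chi\,r^{-2}(\log H)^3,
\end{equation}
which suffices because $\eps$ is arbitrary. The $O(\chi)$ points of $X\setminus U$ can be ignored. Let $\Sigma\subset U$ be the preimage of $S(\kappa,H)$.

For each $p\in\Sigma$ choose a \emph{chart at $p$}, that is, a chart in which $\varpi(0)=p$ and $\phi(0)$ has degree at most $\kappa$ and height at most $H$. By Lemma~\ref{growth}(1), on $|z|\le\frac34$ we have $\delta(\phi(z))\ll\log H$, and $\phi(z)$ has height at most $H^{C_0}$ whenever $\varpi(z)\in\Sigma$. Here $C_0$ does not depend on $T$. Let $N_p$ be the number of $z$ with $|z|\le r$ and $\varpi(z)\in\Sigma$. Let $\Lambda_p\subset W_\C$ be the span of the corresponding vectors $F(z)$, and put $m_p=\dim\Lambda_p$. The Pl\"ucker point of $\Lambda_p$ has bounded degree and height at most $H^C$.

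\begin{lem}
\label{siegel}
One can choose $T$, depending only on $S$, $\kappa$ and $\eps$, so that $m_p<n$ for all $p\in\Sigma$.
\end{lem}

\begin{proof}
Ullmo and Yafaev \cite{uy} proved that a subvariety of $S$ is weakly special if a component of its preimage in $\cD$ is algebraic. So $\phi(\DD)$ lies on no algebraic curve, and $\Phi$ has three coordinates that satisfy no homogeneous relation.

Let $T$ be a large fourth power and $J=T^{5/4}$. There are at least $H^{T^3/2}$ forms $P$ of degree $T$ in these three coordinates with integer coefficients in $[0,H^T]$. The Taylor coefficients of $P(\Phi(z))$ are at most $H^{T+1}$ in modulus, so the first $J$ of them lie in one of at most $H^{2J(T+J+2)}$ cubes of side $H^{-J}$. For large $T$, two forms share a cube. Their difference $P$ satisfies $P(\Phi(z))\ll H^{T+1-\eps J}$ on $|z|\le r$.

If also $\varpi(z)\in\Sigma$, Liouville's inequality says that $P(\Phi(z))$ is zero or has modulus at least $H^{-\kappa(C_0+2)T}$. For large $T$ it is therefore zero. Thus $P$ is a linear form on $W_\C$ that vanishes on $\Lambda_p$ but not on $F(\DD)$.
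\end{proof}

\noindent
We next dispose of the thin part of $U$. Let $\eta=H^{-C_1}$ with $C_1$ a large constant. The set where the injectivity radius is less than $\eta$ has $O(\chi)$ components, each of them a collar or a cusp neighborhood. Suppose that a component contains $p\in\Sigma$, and work in the chart at $p$. A generator $\sigma$ of the fundamental group of the component moves $0$ by less than $2\eta$, so $\phi\circ\sigma=\phi$ by Lemma~\ref{growth}(2). Thus $\Phi$ is a bounded holomorphic function on $\DD/\langle\sigma\rangle$. This is an annulus $a<|\zeta|<1$ with $a\ge0$, and the component lies in the region
\[
a\,e^{1/(C\eta)}<|\zeta|<e^{-1/(C\eta)}.
\]
There the Laurent expansion shows that $\Phi$ varies by $O(e^{-1/(C\eta)})$. An element of $G(\R)^+$ taking $\phi(0)$ to $o$ has norm at most $H^C$, so $\phi$ stays within distance $1$ of $\phi(0)$ on the component. Its values at the points of $\Sigma$ then have height at most $H^C$, and they coincide by Liouville's inequality. So the thin part contributes $O(\chi)$ points of $Z$.

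Among the remaining points of $\Sigma$ choose a maximal subset $\mathcal N$ whose points are at least $r/2$ apart. The region where the injectivity radius lies between $\eta$ and a small absolute constant consists of $O(\chi)$ annuli of width $O(\log H)$ and bounded circumference. Together with the bound on the area of $U$, this gives
\[
\#\mathcal N\ll\chi\,r^{-2}\log H .
\]
Let $n_p\le N_p$ be the number of points of $\Sigma$ within $r/2$ of $p$. We call $p\in\mathcal N$ \emph{rich} if $m_p\ge2$ and $N_p\ge(\log H)^2$. If $p$ is not rich, these $n_p$ points have at most $(\log H)^2$ images in $Z$. To prove \eqref{goal} it is therefore enough to show that
\begin{equation}
\label{richsum}
\sum_{p\ \mathrm{rich},\ m_p=m}n_p\ll\chi\,r^{-1}\log H
\end{equation}
for each $m$ with $2\le m<n$. We fix $m$, write $u=u_m$ and $\Pi=\Pi_m$, and consider only rich points with $m_p=m$.

\begin{lem}
\label{local}
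Let $p$ be rich, and let $w$ be the model given by Lemma~\ref{schottky} in the chart at $p$. Then $\vartheta_m=H^{O(1)}|w|$ on $|z|\le\frac12$. After a rotation of the chart, we also have:
\begin{enumerate}
\item $\dist(\Pi(z),\Lambda_p)\le H^C\max_{|\zeta|\le4r}|w(\zeta)|$ for all $|z|\le4r$;
\item $\dist(\Pi(z),\Lambda_p)\ge H^{-C}e^{N_p/2}\,|w(z)|$ for some $|z|\le4r$;
\item on $|z|\le200r$ we have $w'/w=-\lambda(1+o(1))$ and $u=t(1+o(1))$, with real numbers $t\gg\lambda\gg N_p/r$.
\end{enumerate}
\end{lem}

\begin{proof}
Among the $N_p$ points choose $z_1,\dots,z_m$ such that the $F(z_i)$ span $\Lambda_p$. Liouville's inequality gives
\begin{equation}
\label{wedge}
\|F(z_1)\wedge\dots\wedge F(z_m)\|\ge H^{-C}.
\end{equation}
For each $j\le m$, all $F(z_i)$ lie within $O(\max_{|z|\le r}\vartheta_j)$ of $\Pi_j(0)$. For $j<m$, \eqref{wedge} then shows that $\vartheta_j\ge H^{-C}$ at some point of $|z|\le r$. For $j=m$, it shows that
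\begin{equation}
\label{center}
\dist(\Pi(0),\Lambda_p)\le H^C\max_{|z|\le r}\vartheta_m .
\end{equation}

We claim that $\|e_j\|\ge H^{-C}$ on $|z|\le\frac12$ for $j\le m$. This holds for $j\le1$. On $|z|\le\frac34$ every $\|e_j\|$ is bounded, by Cauchy's inequality. By \eqref{speed}, Lemma~\ref{schottky} and the relation
\[
\|e_{j+1}\|=\vartheta_j\|e_j\|^2/\|e_{j-1}\|,
\]
every $\log\|e_j\|$ is within $O(\log H)$ of a harmonic function there. If the claim holds for some $j<m$, the same relation gives $\|e_{j+1}\|\ge H^{-C}$ at one point of $|z|\le r$. Harnack's inequality extends this to $|z|\le\frac12$ with a larger $C$, and the claim follows.

Since $m\ge2$, we get $\vartheta_1=H^{O(1)}$. Now \eqref{udef} and \eqref{speed} give
\begin{equation}
\label{wsize}
|w|=H^{O(1)}\vartheta_m=H^{O(1)}\|e_{m+1}\|\le H^C\qquad(|z|\le\tfrac12).
\end{equation}
This is the first assertion, and together with \eqref{center} it yields (1).

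Put $h=w'/w$. The injectivity radius at $p$ is at least $\eta$, so $\varpi$ is injective on discs of radius $\eta/C$ with center in $|z|\le\frac12$. On such a disc a nonconstant $w$ takes each value $O(\chi)$ times. Bloch's theorem applied to $\log w$ gives
\[
|h|\ll\chi/\eta\le H^C\qquad(|z|\le\tfrac12).
\]
Hence $|w|$ varies by a bounded factor on a disc $|z|\le\rho$ with $\rho=H^{-C}\le r$.

Let $f$ be the component of $F$ orthogonal to $\Lambda_p$. As $\Lambda_p$ has dimension $m$, we have
\[
\|e_{m+1}(0)\|\ll\max_{j\le m}\|f^{(j)}(0)\|\le H^C\max_{|z|\le\rho}\|f\| .
\]
By \eqref{wsize}, the maximum of $\|f/w\|$ on $|z|\le r$ is thus at least $H^{-C}$. The function $f/w$ is holomorphic and has at least $N_p$ zeros in $|z|\le r$. Their Blaschke factors for the disc $|z|\le4r$ are at most $\frac8{15}<e^{-1/2}$ on $|z|\le r$. So the maximum of $\|f/w\|$ on $|z|\le4r$ is at least $H^{-C}e^{N_p/2}$. Since $F(z)\in\Pi(z)$, we have $\|f(z)\|\ll\dist(\Pi(z),\Lambda_p)$, and (2) follows.

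By (1) and (2), the function $\log|w|$ varies by at least $N_p/3$ on $|z|\le4r$. So $|h|\gg N_p/r$ at a point of this disc. In particular $w$ is not constant, and $h$ has no zeros. The positive harmonic function $\log(H^C/|h|)$ on $|z|<\frac12$ is $O(\log H)$ at that point, so $h'/h\ll\log H$ on $|z|\le\frac14$ by Harnack's inequality. Hence $h=h(0)(1+o(1))$ on $|z|\le200r$. We rotate the chart so that $h(0)=-\lambda<0$, and put $t=-\log|w(0)|$. Harnack's inequality for $\log(H^C/|w|)$ gives $\lambda\ll t+C\log H$, so $t\gg\lambda$. Finally, $u=t+O(1+r\lambda)$ on $|z|\le200r$.
\end{proof}

\noindent
For rich $p$, let $B_p\subset U$ be the image of $|z|\le r$ in the chart at $p$, and let $R$ be the union of these sets. Given a constant $K$, the \emph{slow part} of an arc is the part on which $|\nabla u|\le K$. The next lemma says that it is costly for a gradient arc to return to $R$.

\begin{lem}
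\label{return}
There is a constant $K$ with the following property. Let $\beta$ be a gradient arc of length at least $1$ from $a\in R$ to $b\in R$ whose slow part has length at most $1$. Then
\[
u(b)-u(a)\gg u(a)\qquad\text{and}\qquad\hat\ell(\beta)\gg u(a).
\]
\end{lem}

\begin{proof}
Let $a\in B_p$ and $b\in B_q$. Lift $\beta$ to a path $z(s)$, $0\le s\le\ell$, in the chart at $p$, parametrized by hyperbolic length and with $|z(0)|\le r$. We abbreviate $u(z(s))$ and $\Pi(z(s))$ to $u_s$ and $\Pi^s$. The hypothesis gives
\begin{equation}
\label{fast}
u_{s'}-u_s\ge K(s'-s-1)\qquad(0\le s\le s'\le\ell).
\end{equation}

By Lemmas~\ref{schottky} and \ref{local}(3), the direction of $\nabla u$ on $|z|\le200r$ is within $o(1)$ of the positive real axis. So for some $s_+\ll r$ the point $z(s_+)$ is within $2r$ of $100r$. For any $|z|\le4r$, the modulus $|w|$ decreases along the segment from $z$ to $z(s_+)$. Since $\vartheta_m\le H^C|w|$, we obtain
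\begin{equation}
\label{start}
\dist(\Pi(z),\Pi^{s_+})\le H^C|w(z)|,\qquad e^{-u_{s_+}}\ll|w(z)|\qquad(|z|\le4r).
\end{equation}

Put $\Delta=d\big(\phi(z(0)),\phi(z(\ell))\big)\ll\ell$. The chart at $q$ differs from the chart at $p$ by an automorphism of $\DD$, which we choose to take a lift of $b$ in $|z|\le r$ to $z(\ell)$, and by an element $\gamma\in\Gamma$. By \eqref{cartan} we have $\|\gamma^{\pm1}\|\le H^Ce^{C\Delta}$. Put $\Lambda=\gamma\Lambda_q$, which is $\Lambda_q$ as seen in the chart at $p$. Following $\beta$ backwards in the chart at $q$, we find as before an $s_-=\ell-O(r)$ at which the model of that chart exceeds its maximum modulus on $|z|\le4r$. Lemma~\ref{local}(1) for $q$ therefore gives
\begin{equation}
\label{end}
\dist(\Pi^\ell,\Lambda)\le H^C\exp(C_2\ell-u_{s_-})
\end{equation}
for a constant $C_2$.

Along the path we have $\delta(\phi(z(s)))\ll\log H+s$. By \eqref{udef} and \eqref{speed}, after increasing $C_2$, the speed of $\Pi^s$ is at most $H^C\exp(C_2s-u_s)$. The constant $C_2$ does not depend on $K$, and we take $K=C_2+1$. Integrating from $s_+$ to $\ell$ and using \eqref{fast} and \eqref{end}, we get $\dist(\Pi^{s_+},\Lambda)\le H^Ce^{-u_{s_+}}$. With \eqref{start}, this shows that
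\[
\dist(\Pi(z),\Lambda)\le H^C|w(z)|\qquad\text{for all }|z|\le4r.
\]

Since $N_p\ge(\log H)^2$, comparison with Lemma~\ref{local}(2) shows that $\Lambda\ne\Lambda_p$. On the other hand, parts (1) and (3) of that lemma give $\dist(\Lambda,\Lambda_p)\le e^{-u(a)/2}$. Both Pl\"ucker points have bounded degree and height at most $H^Ce^{C\Delta}$, so Liouville's inequality gives $u(a)\ll\log H+\Delta$. As $u(a)\gg(\log H)^2$, we conclude that
\[
\ell\gg\Delta\gg u(a).
\]
The first assertion now follows from \eqref{fast}. The second follows from Lemma~\ref{growth}(4), because $\log y\ll\log H$ at $a$ and at $b$ by Lemma~\ref{growth}(2).
\end{proof}

\noindent
We can now bound the flow through $R$. Let $\beta$ be a gradient arc, and write $\mathrm{sl}(\beta)$ for the length of its slow part. Let $a_1$ be its first point in $R$, if there is one, and let $a_{i+1}$ be its first point in $R$ at arc length at least $1$ beyond $a_i$. The length of $\beta\cap R$ is at most the number of points $a_i$.

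At most $\mathrm{sl}(\beta)$ of the subarcs from $a_i$ to $a_{i+1}$ have a slow part longer than $1$, and Lemma~\ref{return} applies to all the others. The numbers $u(a_i)\ge1$ increase with $i$. So the first inequality of the lemma allows $O(\log H)$ of these other subarcs with $u(a_i)\le H$, and the second allows $O(\hat\ell(\beta)/H)$ with $u(a_i)>H$. Hence
\[
\mathrm{length}(\beta\cap R)\ll\mathrm{sl}(\beta)+\log H+\hat\ell(\beta)/H .
\]
We integrate this against the measure $\nu$ of Lemma~\ref{flow}. By \eqref{superpose}, the integral of $\mathrm{sl}(\beta)$ is at most $K$ times the area of $U$. Since $H\ge\chi$, we find
\begin{equation}
\label{flux}
\int_R|\nabla u|\,dA\ll\chi\log H .
\end{equation}

It remains to bound this integral from below, allowing for the fact that $B_p$ need not be an embedded disc. In the chart at a rich point $p$, let $\mu$ be the number of deck transformations that move $0$ by at most $r/2$. Each of the $n_p$ points near $p$ has at least $\mu$ lifts in $|z|\le r$, so $N_p\ge\mu n_p$. The points of the orbit of $0$ within distance $3r$ of $0$ are covered by $O(1)$ balls of radius $r/2$ centered on the orbit, and each such ball holds $\mu$ orbit points. So $\varpi$ is at most $C\mu$ to one on $|z|\le r$, and Lemmas~\ref{schottky} and \ref{local}(3) give
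\[
\int_{B_p}|\nabla u|\,dA\gg\mu^{-1}r^2\lambda\gg\mu^{-1}rN_p\ge r\,n_p .
\]
The points of $\mathcal N$ are at least $r/2$ apart, so the sets $B_p$ have bounded overlap. Summing over $p$ and using \eqref{flux}, we obtain \eqref{richsum}. This proves part (1).

For part (2) we need two results on a special point $P\in S$. Let $D_P$ be its discriminant in the sense of \cite{bsy}. By Daw and Orr \cite[Thm.~1.4 and \S1.2]{do}, $P$ lies in $S(\kappa_0,A_0D_P^{A_0})$. By \cite[Thm.~1]{bsy}, whose hypothesis on heights is proved in \cite[Thm.~1.2]{pst}, we have $D_P\le A_0[k_0(P):k_0]^{A_0}$. Here $\kappa_0$ and $A_0$ depend only on $S$.

Let $M$ be the number of special points on $Z$, which is finite \cite[Thm.~1.1]{pst}. By Shimura's reciprocity law their conjugates over $k$ are again special points, and they lie on $Z$. So each has degree at most $M[k:k_0]$ over $k_0$. Part (1) with $\kappa=\kappa_0$ now gives
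\[
M\ll\chi^{1+\eps}\big(M[k:k_0]\big)^{A_0^2\eps}.
\]
As $\eps$ is arbitrary, Theorem~\ref{mainthm} follows.

\section{CM fibers and singular moduli}
\label{apps}

\noindent
In the moduli space $\mathcal A_n$ of principally polarized abelian varieties, the special points are the points with complex multiplication. There the degree of a curve is controlled by its topology.

\begin{proof}[Proof of Corollary \ref{maincor}]
We may assume that the moduli map $B\to\mathcal A_n$ is not constant. The closure $Z$ of its image is defined over $k$ and has genus at most $g$. Over an \'etale cover of $B$ of degree bounded in terms of $n$, the family acquires a level $3$ structure and becomes semistable. The Arakelov inequality of Faltings \cite{faltings} bounds the degree of its Hodge bundle by $O_n(g+s+1)$. Hence $\chi(Z)\ll_n g+s+1$. If $Z$ is weakly special, it has no special points or infinitely many. Otherwise Theorem~\ref{mainthm}(2) applies.
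\end{proof}

\noindent
In $Y(1)^2=\C^2$, the special points are the pairs of singular moduli. The weakly special curves are the horizontal and vertical lines and the curves defined by the modular polynomials. Let $P_D$ be the class polynomial of the imaginary quadratic order of discriminant $D$, and suppose that its degree $h=h(D)$ is at least $2$. The rational curve
\[
y=P_D(x)
\]
is not weakly special, and it contains the $h$ special points $(j,0)$ with $P_D(j)=0$. So the exponent $1$ in Theorem~\ref{mainthm} cannot be lowered. Nor can the genus be left out. For all but finitely many $t\in\Q$, the curve
\[
P_D(x)=t\,P_D(y)
\]
is smooth of degree $h$ in $\PP^2$ and not weakly special, and it contains $h^2$ special points.

If a singular modulus of discriminant $D$ is a coordinate of a special point on a non-special curve $Z\subset\C^2$ over $k$, then that point has at least $h(D)/[k:\Q]$ conjugates on $Z$. Theorem~\ref{mainthm} and Siegel's lower bound for $h(D)$ give
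\[
|D|\ll_\eps\big(\chi(Z)\,[k:\Q]\big)^{2+\eps},
\]
and the examples above show that this exponent is also best possible.

Finiteness for curves in $Y(1)^2$ is due to Andr\'e \cite{andre}. The quantitative results closest to ours are of three kinds.
\begin{enumerate}
\item Edixhoven \cite{edixhoven} intersects the curve with a Hecke translate, assuming the generalized Riemann hypothesis, and Breuer \cite{breuer} made this effective. The use of B\'ezout's theorem costs the square of the degree, whatever the genus.
\item K\"uhne \cite{kuhne} and Bilu, Masser and Zannier \cite{bmz} give unconditional effective bounds, which depend on the height of the curve.
\item Pila \cite{pila} derives from the Pila--Wilkie theorem \cite{pw} a bound that depends only on the degrees of $Z$ and $k$. Binyamini \cite{bin1} made it effective away from one exceptional quadratic field. In \cite{bin2} he proved counting theorems that are polynomial in the degree, with an exponent that is not specified.
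\end{enumerate}
To our knowledge, a bound almost linear in the degree was not available even for rational curves in $Y(1)^2$, with or without the Riemann hypothesis. For torsion points on curves in a torus, the quadratic bound is due to Beukers and Smyth \cite{bs}, and Corvaja and Zannier \cite{cz} saw that a small genus improves the bound on the order of such a point.

Two features of Section~\ref{prelim} have precedents in point counting. Binyamini, Cluckers and Novikov \cite{bcn} remove the zeros of Wronskians from a real algebraic curve to obtain the optimal dependence on its degree. They conclude with P\'olya's form of Rolle's theorem, which fails over $\C$; Lemmas~\ref{local} and \ref{return} take its place here. The use of hyperbolic geometry to control functions that omit three values is central to the complex cells of Binyamini and Novikov \cite{bn}.

We do not claim that the constant in Theorem~\ref{mainthm}(2) is effective, since the lower bound for Galois orbits that we quote is not. Our argument also leaves open whether the number of special points on $Z$ is in fact $O(\chi(Z))$.

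\end{document}
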